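# Simple Gadgets for Monomial Space and Applications to Polynomial Calculus and Resolution

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a lifting theorem from variable space to monomial space in polynomial calculus. It holds over every field, for refutations of any length, and for every gadget that is not a decision list, including *equality* of two bits. Using this theorem and pebbling formulas lifted with equality, we settle two open problems:

- We show that lifted pebbling formulas require monomial space at least proportional to the black-white pebbling price of the graph. This gives 6-CNF formulas of size $O(n)$ that have resolution refutations of linear length and constant width, but require monomial space $\Omega(n/\log n)$.
- We show that polynomial calculus can be asymptotically more space-efficient than resolution. We exhibit 3-CNF formulas that have refutations of nearly linear length and constant monomial space, but require clause space $\Omega(\log n/\log\log n)$. For refutations of polynomial length, this gap is optimal up to the $\log\log n$ factor.

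We also show that twin variables for negative literals can reduce monomial space from $\Omega(n/\log n)$ to a constant on formulas of bounded width.

## 1 Introduction

The *space* of a proof is the memory needed to check it when lines may be erased along the way. In resolution one counts clauses [ET01]. In polynomial calculus (PC), and in its extension with twin variables for negative literals (PCR), one counts monomials [ABRW02].

Clause space is well understood. It is essentially bounded below by width [AD08], and it can be far larger: pebbling formulas composed with XOR have refutations of constant width but need nearly linear clause space [BN08, BN11].

Much less is known about monomial space. There are lower bounds for pigeonhole, random and Tseitin formulas [ABRW02, FLNRT15, BG15, FLMNV13], and monomial space is at least of the order of the square root of resolution width [GKT19]. All of these bounds concern formulas that require large width. Conversely, to our knowledge no formula was known on which polynomials save more than a constant factor in space over clauses.

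Our starting point is the work of de Rezende, Meir, Nordström, Pitassi, Robere and Vinyals [dRMN+20], who separate two versions of cutting planes using pebbling formulas lifted with equality. With this gadget the stronger system can pack many constraints into one equation, while a lifting theorem for simple gadgets shows that the weaker system has no comparable shortcut. We carry this plan over to polynomial calculus. Their lifting theorem passes through communication complexity, and so it only bounds space multiplied by the logarithm of length. Refutations of small space may be exponentially long, so we have to lift to space directly.

### 1.1 A Lifting Theorem for Monomial Space

The *variable space* of a formula $F$ is the least number of distinct variables that a resolution refutation of $F$ must hold in memory at once. We write $F\circ g$ for $F$ with each variable replaced by a fresh copy of a gadget $g$.

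**Theorem 1.1.** *Let $F$ be a $k$-CNF formula of variable space $w$, and let $g$ be any gadget that is not a decision list. Over any field, every PCR refutation of $F\circ g$ has monomial space at least $(w-k)/4$.*

The theorem covers equality of two bits, and every two-party gadget on $q+q$ bits whose rank exceeds $q+1$.

Two earlier results are closest. Ben-Sasson and Nordström [BN11] lift variable space to clause space in resolution. Filmus et al. [FLMNV13] lift width to monomial space using XOR. Theorem 1.1 extends both, up to constants. The difference between width and variable space is essential here, since pebbling formulas have constant width.

### 1.2 The Space of Pebbling Formulas

Whether lifted pebbling formulas require large monomial space is a long-standing question (see [Nor13, FLMNV13, BuN21]). Previous bounds for these formulas deteriorate with the length of the refutation [HN12, BNT13, PR22]. We remove this dependence. Let $\mathrm{bw}(G)$ denote the black-white pebbling price of $G$.

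**Theorem 1.2.** *Let $G$ be a DAG of indegree at most $d$ with one sink, and let $g$ not be a decision list. Then $\mathrm{Peb}_G\circ g$ requires PCR monomial space at least $(\mathrm{bw}(G)-d-1)/4$. In particular, there are 6-CNF formulas of size $O(n)$ with resolution refutations of length $O(n)$ and width $O(1)$ whose monomial space is $\Theta(n/\log n)$ over every field.*

Earlier separations of space from size or degree either depended on the characteristic [FLMNV13] or gave space bounds of order at most $\sqrt n$ [GKT19]. The best gap we know of between width and monomial space was quadratic [Pap23]. The formulas in Theorem 1.2 also have cutting planes refutations of quadratic length and constant line space [dRMN+20, Section 4.3].

### 1.3 Separations Between Proof Systems

Alekhnovich et al. [ABRW02] showed that monomial space can be a constant factor smaller than clause space. It has remained open whether the saving can be larger (see [BuN21]). We show that it can, even without twin variables.

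**Theorem 1.3.** *There are 3-CNF formulas with $n$ clauses that have PC refutations of length $O(n\log n)$ and monomial space $O(1)$ over every field, but require clause space $\Omega(\log n/\log\log n)$ in resolution.*

Polynomial length and constant monomial space imply clause space $O(\log n)$ (Proposition 5.8), so this gap is close to the largest possible for short refutations.

Twin variables are known to reduce the size of algebraic proofs exponentially [dRLNS21]. We obtain a counterpart for space.

**Theorem 1.4.** *There are 5-CNF formulas of size $O(n)$ that have clause space $3$ in resolution and monomial space $O(1)$ in PCR, but require monomial space $\Omega(n/\log n)$ in PC over every field.*

Thus PC and resolution are incomparable with respect to space, and PCR is strictly stronger than both.

### 1.4 Overview of Techniques

**Lifting theorem.** As in [dRMN+20], we first extract a *good* gadget from the given one. We then maintain a family of assignments that satisfy the current configuration and constrain only a few copies of the gadget. To keep their number small we use Hall's theorem, following the locality lemma of [ABRW02] and its refinements [FLNRT15, BG15, FLMNV13].

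In earlier uses of that lemma, an adversary chooses the values of the gadgets as the refutation proceeds. Such an adversary exists only if $F$ requires large width. Our observation is that the application of Hall's theorem never needs to inspect these values. The sets of constrained gadgets can therefore be computed in advance, and they form a refutation of $F$ in small variable space.

**Separations.** We follow [dRMN+20] in choosing a gadget that only the stronger system can store compactly. For Theorem 1.3 we lift the pebbling formula of a path with the *equality of two monomials*,
$$x_1\cdots x_q=y_1\cdots y_q .$$
One binomial then packs $2q$ clauses, and PC can move it along the path in constant space. For the lower bound we repeatedly shrink both the path and a time interval of the resolution refutation, gaining one clause of memory each time. The use of a time interval whose first configuration is true and whose last is false is borrowed from [GKT19].

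For Theorem 1.4 we use the NOR gadget. A single monomial in twin variables expresses that many such gadgets are true, whereas our lifting theorem still applies to PC. Asymmetric substitutions of this kind also appear in the size separations of [dRLNS21].

### 1.5 Organization of This Paper

Section 2 fixes definitions. We prove the lifting theorem in Section 3 and apply it to pebbling formulas in Section 4, obtaining Theorems 1.2 and 1.4. Section 5 separates monomial space from clause space, and Section 6 lists open problems.

## 2 Preliminaries

### 2.1 Resolution and Polynomial Calculus

A refutation is a sequence of *configurations* $M_0=\emptyset,M_1,\dots,M_L$, which are sets of lines. Each step downloads an axiom, infers a line from lines in memory, or erases a line. The *length* is $L$.

In *resolution* the lines are clauses, one infers $A\vee B$ from $A\vee x$ and $B\vee\neg x$, and $M_L$ contains the empty clause. The *clause space* is $\max_t|M_t|$.

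In *PC* the lines are polynomials $p$ over a field, read as equations $p=0$. We identify true with $1$. The axioms are the polynomials $x^2-x$ and, for each clause $C$ of the formula,
$$E(C)=\prod_{x\in C}(1-x)\prod_{\neg x\in C}x .$$
One may infer a linear combination of two lines or the product of a line with a variable, and $M_L$ contains $1$. *PCR* adds a twin $\bar x$ for each variable, adds the axioms $x+\bar x-1$, and uses $\bar x$ in place of $1-x$ in $E(C)$.

The *monomial space* is the largest total number of monomials in a configuration. PCR simulates resolution with a constant additive loss in space [ABRW02]. On Boolean assignments, a monomial is a conjunction of literals. In PC all these literals are positive.

### 2.2 Gadgets and Lifted Formulas

A *gadget* is a function $g\colon\{0,1\}^q\to\{0,1\}$. To form $F\circ g$, we give each variable of $F$ a *block* of $q$ fresh variables. We replace each clause $C$ by a CNF formula $C\circ g$ stating that the values of $g$ on the blocks satisfy $C$. The lower bounds in Sections 3 and 4 hold for every choice of this encoding.

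A *decision list* tests literals on distinct variables in a fixed order and outputs a bit associated with the first true literal, or a default bit if there is none. Constant functions are decision lists.

We use only the following property of refutations of lifted formulas.

**Observation 2.1.** *Suppose that $F\circ g$ has a PCR refutation of length $L$ and monomial space $s$. Then for some $T\le L$ there are Boolean functions $f_0,\dots,f_T$ and clauses $C_1,\dots,C_T\in F$ such that:*

1. *$f_0\equiv1$ and $f_T\equiv0$;*
2. *$f_{t-1}\wedge(C_t\circ g)$ implies $f_t$;*
3. *each $f_t$ is determined by the values of a set $\mathcal M_t$ of at most $s$ conjunctions of literals.*

*For a PC refutation, these conjunctions contain only positive literals.*

*Proof.* Let $T$ be the number of downloads of clauses of $F\circ g$, and let the $t$-th one come from $C_t\circ g$. Let $f_t$ state that all polynomials vanish in the configuration just before download $t+1$, or in the last configuration if $t=T$. All other steps are sound. ∎

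We call such a sequence a *trace* of space $s$ for $F\circ g$. If we fix the same positions in every block to constants, turning $g$ into $g'$, we obtain a trace of space $s$ for $F\circ g'$.

### 2.3 Pebbling

Let $G$ be a DAG with one sink. The formula $\mathrm{Peb}_G$ has a variable $z_v$ for each vertex. It contains the clause $z_v\vee\bigvee_{u\in\mathrm{pred}(v)}\neg z_u$ for every vertex $v$, and the clause $\neg z_v$ for the sink $v$.

In the *black-white pebble game*, a white pebble may be placed, and a black pebble removed, at any time. Placing a black pebble or removing a white one requires all predecessors of the vertex to carry pebbles. A *complete* pebbling starts and ends with the empty graph and pebbles the sink at some point. The price $\mathrm{bw}(G)$ is the least number of pebbles that suffices for a complete pebbling. The *black* price is defined in the same way without white pebbles.

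**Theorem 2.2** ([GT78, HPV77]; see [Nor13]). *There are single-sink DAGs with $n$ vertices and indegree at most $2$ whose black-white price is $\Omega(n/\log n)$. Every such DAG has black price $O(n/\log n)$.*

**Proposition 2.3** ([BN08, BN11]). *Fix a nonconstant gadget $g$, and let $G$ have $n$ vertices and bounded indegree. Then $\mathrm{Peb}_G\circ g$ has a resolution refutation of constant width and length $O(n)$. It also has one of constant width whose clause space is at most a constant times the black price of $G$.*

PC simulates refutations of constant width with a constant-factor loss in length and space, since $E(C)$ then has $O(1)$ monomials.

## 3 Lifting Variable Space to Monomial Space

We use the following description of variable space, which is a form of Dalmau's pebble-relation game [Dal05].

**Definition 3.1.** A *schedule* for $F$ is a sequence $(P_1,C_1),\dots,(P_T,C_T)$, where $C_t\in F$ and $P_t$ is a set of variables containing those of $C_t$. Its *width* is $\max_t|P_t|$. A *run* is a sequence of assignments $z_t\colon P_t\to\{0,1\}$ such that $z_t$ satisfies $C_t$ and agrees with $z_{t-1}$ on $P_{t-1}\cap P_t$. The schedule is *refuting* if it has no run.

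A refuting schedule of width $w$ gives a resolution refutation in variable space $w$. At step $t$, download $C_t$ and eliminate the variables of $P_t\setminus P_{t+1}$ by taking all resolvents, where $P_{T+1}=\emptyset$. Eliminating a variable in this way amounts to quantifying it existentially, so the empty clause is derived.

**Definition 3.2.** A nonconstant gadget $g$ is *good* if for every position $i$ and all $b,c\in\{0,1\}$, some $x\in g^{-1}(b)$ has $x_i=c$. It is *half-good* if this holds for $c=0$.

Good gadgets are called non-authoritarian in [BN11]. Equality of two bits is good, and $\mathrm{NOR}(y,y')=\neg y\wedge\neg y'$ is half-good. The next theorem implies Theorem 1.1.

**Theorem 3.3.** *Let $F$ be a $k$-CNF formula. Suppose that $F\circ g$ has a refutation of length $L$ and monomial space $s$, either*

*(a) in PCR, where $g$ is not a decision list, or*

*(b) in PC, where $g$ is half-good.*

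*Then $F$ has a refuting schedule with at most $L$ steps and width at most $4s+k$.*

### 3.1 Extracting a Good Gadget

**Lemma 3.4.** *Every gadget that is not a decision list has a good restriction. A two-party gadget on $q+q$ bits of rank greater than $q+1$ is not a decision list.*

*Proof.* We prove the first claim by induction on the number of variables. If $g$ is not a decision list, then it is nonconstant. If it is also not good, then some setting $x_i=c$ makes it constant. The restriction to $x_i=1-c$ cannot be a decision list, since otherwise $g$ would be one. We apply the induction hypothesis to that restriction.

For the second claim, consider the matrix of a decision list. A row depends only on which of the row player's literals is the first to be true, if any. So there are at most $q+1$ distinct rows. ∎

By Lemma 3.4 and the closure of traces under restriction, we may assume in case (a) that $g$ is good. Call a literal *allowed* if we are in case (a), or if it is positive. In both cases the trace uses only allowed literals, and $g$ has the following property.

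> (∗) For every allowed literal on a block and every $b\in\{0,1\}$, some assignment to the block gives $g$ the value $b$ and makes the literal false.

### 3.2 Proof of Theorem 3.3

A *piece* is either a single block, or two blocks together with a *tie*. A tie consists of one allowed literal from each of the two blocks, and it is *respected* if at least one of them is false. A *frame* $\mathcal A$ is a set of pieces that share no blocks. Its *support* $\mathrm{supp}(\mathcal A)$ is the set of variables of $F$ whose blocks occur in it.

Let $z$ assign values to at least the variables in $\mathrm{supp}(\mathcal A)$. We write $H(\mathcal A,z)$ for the set of total assignments to the variables of $F\circ g$ that respect all ties and give $g$ the value $z_u$ on the block of each $u\in\mathrm{supp}(\mathcal A)$.

Property (∗) extends to pieces.

> (∗∗) For every piece, every prescription of the values of $g$ on its blocks, and every allowed literal on these blocks, some assignment to the piece has the prescribed values, respects the tie if there is one, and makes the literal false.

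Indeed, apply (∗) to the given literal in its own block, and to the literal of the tie in the other block. In particular, $H(\mathcal A,z)$ is never empty.

The main point of the next lemma is that $\mathcal A'$ does not depend on $z$.

**Lemma 3.5 (Shrinking Lemma).** *Let $\mathcal A$ be a frame and let $\mathcal M$ be a set of at most $s$ conjunctions of allowed literals. There is a frame $\mathcal A'$ with $\mathrm{supp}(\mathcal A')\subseteq\mathrm{supp}(\mathcal A)$ and $|\mathrm{supp}(\mathcal A')|\le4s$ that has the following property. For every $z\colon\mathrm{supp}(\mathcal A)\to\{0,1\}$ and every $\beta\in H(\mathcal A',z)$, there is an $\alpha\in H(\mathcal A,z)$ with $m(\alpha)=m(\beta)$ for all $m\in\mathcal M$.*

We first derive the theorem from the lemma.

*Proof of Theorem 3.3.* Fix the trace, and let $\mathcal A_0$ be the empty frame. For $t=1,\dots,T$, define the following:

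- $\mathcal B_t$ is $\mathcal A_{t-1}$ together with a single-block piece for each variable of $C_t$ outside $\mathrm{supp}(\mathcal A_{t-1})$.
- $P_t=\mathrm{supp}(\mathcal B_t)$.
- $\mathcal A_t$ is the frame given by Lemma 3.5 for $\mathcal B_t$ and $\mathcal M_t$.

The pairs $(P_t,C_t)$ form a schedule of width at most $4s+k$. Suppose that it has a run $z_1,\dots,z_T$, and let $z_0$ be the empty assignment. We show by induction that $f_t=1$ on all of $H(\mathcal A_t,z_t)$. This is clear for $t=0$.

Let $t\ge1$. The assignments $z_{t-1}$ and $z_t$ agree on $\mathrm{supp}(\mathcal A_{t-1})$, since this set lies in both of their domains. Hence
$$H(\mathcal B_t,z_t)\subseteq H(\mathcal A_{t-1},z_{t-1}).$$
So every $\alpha\in H(\mathcal B_t,z_t)$ satisfies $f_{t-1}$. It also satisfies $C_t\circ g$, because $z_t$ satisfies $C_t$. Therefore it satisfies $f_t$. Since $f_t$ is determined by $\mathcal M_t$, Lemma 3.5 shows that every $\beta\in H(\mathcal A_t,z_t)$ satisfies $f_t$ as well.

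For $t=T$ this contradicts $f_T\equiv0$, because $H(\mathcal A_T,z_T)$ is nonempty. ∎

*Proof of Lemma 3.5.* For $\Gamma\subseteq\mathcal M$, let $N(\Gamma)$ be the set of pieces of $\mathcal A$ that share a variable with some member of $\Gamma$. Choose an inclusion-maximal $\Gamma$ with $|N(\Gamma)|\le2|\Gamma|$. By maximality, every nonempty $\Delta\subseteq\mathcal M\setminus\Gamma$ satisfies
$$|N(\Delta)\setminus N(\Gamma)|>2|\Delta| .$$
By Hall's theorem, we can give each $m\in\mathcal M\setminus\Gamma$ two pieces $Q_m,Q'_m\in N(\{m\})\setminus N(\Gamma)$ so that all these pieces are distinct. Choose literals $a_m$ and $a'_m$ of $m$ lying in $Q_m$ and $Q'_m$, respectively.

The frame $\mathcal A'$ consists of the pieces in $N(\Gamma)$ and one new piece for each $m\notin\Gamma$. The new piece comprises the blocks of $a_m$ and $a'_m$, with these two literals as its tie. No block is used twice, and
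$$|\mathrm{supp}(\mathcal A')|\le4|\Gamma|+2|\mathcal M\setminus\Gamma|\le4s .$$

Given $z$ and $\beta\in H(\mathcal A',z)$, we obtain $\alpha$ from $\beta$ by reassigning each piece $Q\in\mathcal A\setminus N(\Gamma)$. Using (∗∗), we give its blocks the values prescribed by $z$ and respect its tie. If $Q=Q_m$, we also make $a_m$ false. Then $\alpha\in H(\mathcal A,z)$.

A conjunction in $\Gamma$ contains no reassigned variable, so its value is unchanged. A conjunction $m\notin\Gamma$ is false under $\alpha$ because $a_m$ is false. It is false under $\beta$ because $\beta$ respects the tie on $a_m$ and $a'_m$. ∎

## 4 Application: The Monomial Space of Pebbling Formulas

In this section we prove the following statement, which bounds time as well as space.

**Theorem 4.1.** *Let $G$ have indegree at most $d$. Suppose that $\mathrm{Peb}_G\circ g$ has a refutation of length $L$ and monomial space $s$, under assumption (a) or (b) of Theorem 3.3. Then $G$ has a complete black-white pebbling with at most $4s+d+1$ pebbles and at most $4L$ moves.*

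Thus every time-space lower bound for black-white pebbling transfers to PCR with only a constant-factor loss, as it does to resolution [BN11]. Theorem 4.1 follows from Theorem 3.3 with $k=d+1$ and the next lemma.

### 4.1 From Schedules to Pebblings

The connection between variable space and pebbling is due to Ben-Sasson [Ben09]. We give a short proof for schedules.

**Lemma 4.2.** *If $\mathrm{Peb}_G$ has a refuting schedule with $T$ steps and width $w$, then $G$ has a complete black-white pebbling with at most $w$ pebbles and at most $4T$ moves.*

*Proof.* A *copy* of a vertex $v$ is a maximal interval of steps $t$ with $z_v\in P_t$. Introduce a variable for each copy, and let $C'_t$ be $C_t$ with each variable replaced by its copy containing $t$. Runs correspond to satisfying assignments of the Horn formula $\bigwedge_tC'_t$, so this formula is unsatisfiable.

Let $D$ be the least set of copies closed under those clauses $C'_t$ that have a positive literal. Setting exactly the copies in $D$ to true satisfies all such clauses. Some sink clause must then be false, so $D$ contains a copy of the sink.

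For each $c\in D$, choose a step $\tau(c)\in c$ such that the positive literal of $C'_{\tau(c)}$ is $c$ and all its other variables lie in $D$. These steps are distinct, so $|D|\le T$. For $t=1,\dots,T$, make the following moves in order:

1. Place a white pebble on the vertex of each copy in $D$ that starts at $t$.
2. If $t=\tau(c)$, remove the white pebble from the vertex of $c$ and place a black pebble there.
3. Remove the pebble from the vertex of each copy in $D$ that ends at $t$.

The moves in item 2 are legal, because the current copies of all predecessors lie in $D$ and therefore carry pebbles. The pebbles removed in item 3 are black, because $\tau(c)\in c$. At step $t$, only vertices whose variables lie in $P_t$ carry pebbles. Each copy in $D$ accounts for four moves. ∎

*Proof of Theorem 1.2.* The general bound follows from Theorem 4.1. For the second statement, take the graphs of Theorem 2.2 and let $g$ be equality of two bits. The upper bounds follow from Theorem 2.2 and Proposition 2.3. ∎

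### 4.2 Twin Variables Save Space

*Proof of Theorem 1.4.* Take the graphs of Theorem 2.2, and substitute $\mathrm{NOR}(y_v,y'_v)$ for $z_v$. The sink $v$ contributes the clause $y_v\vee y'_v$. Every vertex $v$ contributes the clauses $D_v\vee\neg y_v$ and $D_v\vee\neg y'_v$, where
$$D_v=\bigvee_{u\in\mathrm{pred}(v)}(y_u\vee y'_u).$$
This is a 5-CNF formula. Since NOR is half-good, Theorem 4.1 gives the lower bound for PC.

For the upper bound, let $v_1,\dots,v_n$ be a topological order, and put $B_i=\bigvee_{j\le i}(y_{v_j}\vee y'_{v_j})$. The sink clause is a subclause of $B_n$. Given a subclause of $B_i$, at most two resolution steps with the clauses of $v_i$ produce a subclause of $B_{i-1}$. This uses clause space $3$, and $B_0$ is empty.

PCR simulates this refutation in constant space. There $B_i$ becomes a single monomial, which equals $1$ exactly when the first $i$ gadgets are all true. ∎

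This example also shows that the assumption on $g$ in Theorem 1.1 cannot be dropped.

## 5 Application: Separating Monomial Space from Clause Space

We now define the formulas for Theorem 1.3. For $j=1,\dots,N$, block $j$ consists of variables $x_{j,1},\dots,x_{j,q},y_{j,1},\dots,y_{j,q}$. Put
$$X_j=\prod_ix_{j,i},\qquad Y_j=\prod_iy_{j,i}.$$
The *value* of block $j$ is $1$ if $X_j=Y_j$, and $0$ otherwise. Write $\neg X_j$ for the clause $\bigvee_i\neg x_{j,i}$, and define $\neg Y_j$ similarly. The values $1$ and $0$ are expressed by the clause sets
$$\mathrm{Eq}_j=\{\neg X_j\vee y_{j,i},\ \ \neg Y_j\vee x_{j,i}: i\in[q]\},$$
$$\mathrm{Neq}_j=\{\neg X_j\vee\neg Y_j\}\cup\{x_{j,i}\vee y_{j,i'}: i,i'\in[q]\}.$$

The lifted pebbling formula of the path on $N$ vertices consists of $N+1$ groups of *long clauses*, which we call *links*:

- Link $0$ is $\mathrm{Eq}_1$.
- For $1\le j<N$, link $j$ is $\{A\vee B: A\in\mathrm{Neq}_j,\ B\in\mathrm{Eq}_{j+1}\}$.
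- Link $N$ is $\mathrm{Neq}_N$.

The 3-CNF formula $\Phi_{N,q}$ replaces each long clause $\lambda_1\vee\dots\vee\lambda_w$ by the *chain*
$$\lambda_1\vee e_1,\qquad \neg e_{i-1}\vee\lambda_i\vee e_i\quad(1<i<w),\qquad \neg e_{w-1}\vee\lambda_w,$$
using fresh variables $e_i$ for each chain. It has $\Theta(Nq^4)$ clauses.

**Lemma 5.1.** *Over every field, $\Phi_{N,q}$ has a PC refutation of length $O(Nq^5)$ and monomial space $O(1)$.*

**Lemma 5.2.** *Let $s\ge1$, $q=s+1$ and $N=(18s^2)^s+2$. Then $\Phi_{N,q}$ has no resolution refutation in clause space $s$.*

*Proof of Theorem 1.3.* With the parameters of Lemma 5.2, the number $n$ of clauses satisfies $\log n=\Theta(s\log s)$. Hence $s=\Theta(\log n/\log\log n)$, and the length in Lemma 5.1 is $O(nq)=O(n\log n)$. ∎

### 5.1 A Refutation in Constant Monomial Space

*Proof of Lemma 5.1.* A line with $O(1)$ monomials can be multiplied by a polynomial with $O(1)$ monomials of degree $O(q)$ in $O(q)$ steps and constant space. One multiplies by one variable at a time and erases the intermediate lines.

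*Recovering long clauses.* Every long clause has at most three positive literals. We recover it by resolving along its chain, using the identity
$$E(A\vee B)=E(B)\,E(A\vee e)+E(A)\,E(\neg e\vee B)$$
for clauses $A$ and $B$ on disjoint variables. Every intermediate clause has at most four positive literals, and hence at most $16$ monomials. So each long clause can be derived in $O(q^2)$ steps and constant space whenever it is needed.

*Packing a link into one polynomial.* Define $u_j=X_j-Y_j$ and $v_j=X_j+Y_j-1$. Omit the index $j$, write $X_{<i}=x_1\cdots x_{i-1}$, and define $Y_{<i}$ similarly. Telescoping gives
$$u=\sum_iY_{<i}\,X(1-y_i)-\sum_iX_{<i}\,Y(1-x_i),$$
$$v=XY-\sum_{i,i'}X_{<i}Y_{<i'}\,(1-x_i)(1-y_{i'}).$$
These identities express $u_j$ and $v_j$ as sums of monomial multiples of the translations of $\mathrm{Eq}_j$ and $\mathrm{Neq}_j$, respectively. When the terms are added in lexicographic order, every partial sum has $O(1)$ monomials.

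We can therefore derive $u_1$ from link $0$ and $v_N$ from link $N$ in constant space. By nesting the two summations, we derive $v_ju_{j+1}$ from link $j$ in constant space and $O(q^5)$ steps.

*Moving along the path.* The polynomial $r_j=2(X_j^2-X_j)+2(Y_j^2-Y_j)$ can be derived in constant space and $O(q^2)$ steps, using
$$X^2-X=\sum_iX_{<i}^2\,(x_i^2-x_i)\,x_{i+1}\cdots x_q$$
and the same identity for $Y$. Expanding the squares shows that $u_j^2+v_j^2-r_j=1$. Hence
$$u_{j+1}=(u_ju_{j+1})\cdot u_j+v_j\cdot(v_ju_{j+1})-u_{j+1}\cdot r_j .$$
So from $u_j$ and link $j$ we derive $u_{j+1}$, after which we erase everything else. At the end we derive $u_N^2+v_N^2-r_N=1$. ∎

### 5.2 The Clause Space Lower Bound

Fix the parameters of Lemma 5.2. Suppose for contradiction that $M_0,\dots,M_L$ is a resolution refutation in clause space $s$.

The *type* of an assignment to block $j$ is the pair $(X_j,Y_j)$. Types $11$ and $00$ have value $1$, and types $10$ and $01$ have value $0$.

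**Observation 5.3.**

1. *Every assignment to at most $s$ variables of a block extends to an assignment of value $1$.*
2. *If such a partial assignment extends to a type other than $00$, then it also extends to an assignment of value $0$.*
3. *Every literal on a block is true under some assignment of value $0$.*

*Proof.* Since $q>s$, some $x$-variable and some $y$-variable are unassigned. For item 1, set both to $0$. For item 2, suppose by symmetry that the given extension has $X_j=1$. Set all $x$-variables to $1$ and an unassigned $y$-variable to $0$. For item 3, note that every literal is true under an assignment of type $10$ or $01$. ∎

To *point* a chain at its literal $\lambda_p$ is to set $e_i=1$ exactly for $i<p$. If $\lambda_p$ is true, this satisfies the whole chain.

**Definition 5.4.** A *context* with *free interval* $I=[a,b]\subseteq[2,N-1]$, where $a\le b$, is a partial assignment of the following form:

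- Blocks $j<a$ are assigned and have value $1$.
- Blocks $j>b$ are assigned and have value $0$.
- In each link $j\notin[a-1,b]$, every chain points at a true literal.
- All other variables are unassigned.

The first two conditions make every long clause of the links $j\notin[a-1,b]$ true. So the chains of these links can always be pointed as required.

A context *satisfies* a clause if it makes some literal true, and *falsifies* it if it makes all literals false. It satisfies a configuration if it satisfies every clause, and falsifies it if it falsifies some clause. A clause that $\rho$ does not satisfy is *$\rho$-live*.

No context falsifies an axiom, since each axiom is either satisfied or contains an unassigned chain variable. A context that satisfies two clauses cannot falsify their resolvent. Consequently, *no context satisfies $M_t$ and falsifies $M_{t+1}$.*

**Definition 5.5.** A *$k$-window* is a context $\rho$ together with times $t_1<t_2$ such that $\rho$ satisfies $M_{t_1}$, $\rho$ falsifies $M_{t_2}$, and each $M_t$ with $t_1<t<t_2$ has at most $k$ $\rho$-live clauses. Its *size* is the size of the free interval of $\rho$.

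**Lemma 5.6.** *Let $1\le k\le s$ and $h\ge1$. If there is a $k$-window of size at least $18s^2h$, then there is a $(k-1)$-window of size $h$.*

*Proof of Lemma 5.2.* Any context with free interval $[2,N-1]$, together with the times $0$ and $L$, is an $s$-window of size $(18s^2)^s$. Applying Lemma 5.6 $s$ times gives a $0$-window. Its context satisfies $M_{t_2-1}$ and falsifies $M_{t_2}$, which is impossible. ∎

To prove Lemma 5.6, we first show that any configuration can be decided without creating blocks of type $00$.

**Lemma 5.7.** *Let $\sigma$ be a context whose free interval $J$ has size at least $(3s^2+1)(h+1)$, and let $M$ be a set of at most $s$ clauses. There is a context $\sigma'\supseteq\sigma$ with a free interval $J'\subseteq J$ of size $h$ such that $\sigma'$ satisfies or falsifies $M$,* and *no block of $J\setminus J'$ has type $00$.*

*Proof.* Write $J=[a,b]$. Say that the variables of block $j$ and the chain variables of link $j$ have *index* $j$. For each clause of $M$, consider the indices of its variables that lie in $[a-1,b-1]$. Mark the $3s$ largest of them, or all of them if there are fewer.

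At most $3s^2$ indices are marked. So $[a-1,b-1]$ contains an interval $[a'-1,b']$ of $h+1$ unmarked indices. Put $J'=[a',b']$.

Call a clause of $M$ *exposed* if it has a variable with index in $[a'-1,b']$. An exposed clause has $3s$ marked indices in $[b'+1,b-1]$. Greedily choose one such index $j_D$ for each exposed clause $D$, so that any two chosen indices differ by at least $2$. This is possible because each earlier choice excludes only three values.

We satisfy each exposed $D$ through a literal of index $j_D$, using Observation 5.3(3):

- If it is a block literal, assign block $j_D$ so that it has value $0$ and the literal is true.
- If it is a chain literal $e_i$ or $\neg e_i$, point the chain at its last or first literal, respectively. That literal lies in block $j_D$ or $j_D+1$. Assign its block so that it has value $0$ and the literal is true.

These choices involve distinct blocks of $[b'+1,b]$ and distinct links. Give the remaining blocks of $[b'+1,b]$ value $0$, and give the blocks of $[a,a'-1]$ type $11$. Finally, point the remaining chains of links outside $[a'-1,b']$ at true literals.

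The resulting context $\sigma'$ satisfies every exposed clause, and it assigns all variables of every other clause of $M$. ∎

*Proof of Lemma 5.6.* Let $(\rho,t_1,t_2)$ be the given window, with free interval $[a,b]$. Put $m=(3s^2+1)(h+1)$, so that $2m+2\le18s^2h$. Define
$$A=[a,a+m-1],\qquad B=[b-m+1,b].$$
At least two blocks lie between $A$ and $B$, so $a+m<b-m$.

Call a context extending $\rho$ *admissible* if its free interval is $A$, or if its free interval is $B$ and block $b-m$ has type $11$. Let $t\in[t_1,t_2)$ be the largest time such that some admissible context $\sigma$ satisfies $M_t$. The time $t_1$ qualifies, so $t$ exists. Let $t'>t$ be the first time such that $t'=t_2$ or $M_{t'}$ has $k$ $\sigma$-live clauses.

Apply Lemma 5.7 to $\sigma$ and $M_{t'}$ to obtain $\sigma'$. If $\sigma'$ falsifies $M_{t'}$, then $(\sigma',t,t')$ is a $(k-1)$-window of size $h$, and we are done. We show that the other outcome is impossible.

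Suppose that $\sigma'$ satisfies $M_{t'}$. Then $t'<t_2$, since $\rho$ falsifies $M_{t_2}$. So $M_{t'}$ has $k$ $\sigma$-live clauses, and these are all of its $\rho$-live clauses. From each of them choose a literal that is true under $\sigma'$. The chosen literals are unassigned by $\sigma$.

If a chosen literal is a block literal, we *pin* it. If it is a chain literal, we pin the pointer of its chain and the block literal at which the chain points under $\sigma'$. At most $s$ block literals are pinned, and all of them are true under $\sigma'$. We now build an admissible context that keeps all pins and has the other free interval.

*Case 1: $\sigma$ has free interval $A$.* The pinned block literals lie in blocks $a-1,\dots,a+m$, and block $a-1$ is already assigned by $\rho$. By Observation 5.3(1), we can give blocks $a,\dots,a+m$ value $1$ while keeping their pinned literals true. Give blocks $a+m+1,\dots,b-m$ type $11$, and leave $B$ free. The pinned chains belong to links $a-1,\dots,a+m-1$, all of which a context with free interval $B$ assigns.

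*Case 2: $\sigma$ has free interval $B$.* The pinned block literals lie in blocks $b-m,\dots,b+1$, and block $b+1$ is already assigned by $\rho$. None of the blocks $b-m,\dots,b$ has type $00$ under $\sigma'$. For block $b-m$ this follows from admissibility, and for the others from Lemma 5.7. By Observation 5.3(2), we can give these blocks value $0$ while keeping their pinned literals true. Give blocks $a+m,\dots,b-m-1$ value $0$, and leave $A$ free. The pinned chains belong to links $b-m,\dots,b$, all of which a context with free interval $A$ assigns.

In both cases we keep the pinned pointers, whose literals are still true, and point the other required chains at true literals. This gives an admissible context under which all chosen literals are true. It therefore satisfies $M_{t'}$. Since $t<t'<t_2$, this contradicts the choice of $t$. ∎

### 5.3 The Gap Is Nearly Optimal for Short Refutations

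The following is the standard binary search argument; compare [HN12, PR22].

**Proposition 5.8.** *A formula with a PCR refutation of length $L$ and monomial space $s$ has clause space at most $s\lceil\log_2L\rceil+O(1)$.*

*Proof.* Build a decision tree that uses binary search to find a true configuration followed by a false one. To evaluate a monomial, query its variables until a false literal is found or none is left.

Each evaluation is a tree in which every inner node has a leaf as a child, so it adds at most one to the Strahler number. The whole tree therefore has Strahler number at most $s\lceil\log_2L\rceil$. At each leaf, the queried values falsify the clause downloaded at the step that was found. The tree is thus a tree-like resolution refutation, and its clause space exceeds its Strahler number by at most a constant [ET01]. ∎

## 6 Concluding Remarks

We have shown that simple gadgets lift variable space to monomial space. This gives lower bounds for pebbling formulas that do not depend on length. We have also used equations that pack many clauses to separate the space measures of resolution, PC and PCR. Several questions remain.

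Theorem 1.3 is nearly optimal only for refutations of polynomial length. Can exponentially long refutations give a polynomial gap between clause space and monomial space? For short refutations, can the factor $\log\log n$ be removed?

Our lifting theorem for PCR excludes decision lists, and Section 4.2 shows that it fails for some of them. The most interesting remaining case is that of pebbling formulas lifted with OR, for which clause space lower bounds are known on special graphs [NH13].

Finally, for bounded indegree and a fixed gadget that is not a decision list, the monomial space of $\mathrm{Peb}_G\circ g$ lies between the black-white and the black price of $G$, up to constant factors. It would be interesting to determine which of the two, if either, characterizes it.
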